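\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diam}{diam}

\title[Uniform exponential growth and finite index]{Uniform exponential growth does not pass to subgroups of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

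\begin{abstract}
We construct a finitely presented group of uniform exponential growth in which a subgroup of index two has non-uniform exponential growth.
So uniform exponential growth is not a commensurability invariant.
More generally, we determine which patterns of uniform and non-uniform growth occur among the subgroups that contain a given normal subgroup of finite index.
The proof rests on an explicit finitely presented acylindrically hyperbolic group of non-uniform exponential growth.
As an application, we answer a question of Bartholdi by finding uncountable open sets of marked groups of non-uniform exponential growth.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set $S$, and let $\gamma_G^S(\ell)$ be the number of elements of word length at most $\ell$.
This function is submultiplicative, which leads to the \emph{exponential growth rate} and the \emph{infimal exponential growth rate}
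\[
\omega(G,S)=\lim_{\ell\to\infty}\gamma_G^S(\ell)^{1/\ell}=\inf_{\ell\geq1}\gamma_G^S(\ell)^{1/\ell},
\qquad
\omega(G)=\inf_S\omega(G,S).
\]
If $G$ has exponential growth, this growth is called \emph{uniform} when $\omega(G)>1$ and \emph{non-uniform} when $\omega(G)=1$.
Gromov~\cite{Gro81} asked whether the second case occurs.
It does not among hyperbolic groups~\cite{Kou98} or linear groups in characteristic zero~\cite{EMO05}, and the first examples were found by Wilson~\cite{Wil04}.
Bartholdi and Erschler~\cite{BE15} obtained many more from their work on inverted orbits~\cite{BE12}.
Recently, Sauer and Schesler~\cite{SS26} proved that Thompson's group $V$ has non-uniform exponential growth, which gave the first finitely presented example.

Exponential growth is visible in any one Cayley graph, whereas its uniformity involves all generating sets at once.
This makes even the simplest permanence properties delicate; see~\cite{GH97,dlH02,Man12} for this circle of problems.
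Clearly $\omega$ cannot increase when one passes to a quotient.
For a subgroup $H\leq G$ of finite index $d$, Shalen and Wagreich~\cite{SW92} observed that $H$ is generated by its elements of length at most $2d-1$ with respect to any generating set of $G$.
Therefore
\begin{equation}\label{eq:SW}
\omega(G)\geq\omega(H)^{1/(2d-1)},
\end{equation}
and uniform exponential growth passes from $H$ up to $G$.
This is a routine first step in proofs of uniform exponential growth.
The argument cannot be reversed, because most generating sets of $H$ do not arise in this way from generating sets of $G$.

\begin{question}
Does uniform exponential growth pass to subgroups of finite index?
Equivalently, is it a commensurability invariant?
\end{question}

Our main result is that the answer is negative.
Let us say that $G$ \emph{contains free subgroups uniformly} if there is an $\ell$ such that, for every finite generating set of $G$, the ball of radius $\ell$ contains a basis of a free group of rank two.
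In this case $\omega(G)\geq3^{1/\ell}$.

\begin{introtheorem}\label{thm:A}
There is a finitely presented group $G$ with a subgroup $H$ of index two such that $G$ has uniform exponential growth and $H$ has non-uniform exponential growth.
In fact, $G$ contains free subgroups uniformly.
\end{introtheorem}

A group that contains free subgroups uniformly is uniformly non-amenable, and a uniformly non-amenable group has uniform exponential growth~\cite{ABL05}.
By Theorem~\ref{thm:A}, none of these three properties is a commensurability invariant.

One may ask more precisely which subgroups of finite index can have non-uniform growth.
Given an epimorphism $\chi$ from $G$ to a finite group $F$, consider the subgroups $K\leq F$ with $\omega(\chi^{-1}(K))=1$.
They form a family that is closed under conjugation and, by~\eqref{eq:SW}, under taking subgroups.
There is no further restriction.

\begin{introtheorem}\label{thm:B}
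Let $F$ be a finite group, and let $\mathcal F$ be a non-empty family of subgroups of $F$ that is closed under conjugation and under taking subgroups.
There are a finitely presented Kazhdan group $G$ and an epimorphism $\chi\colon G\to F$ such that, for every $K\leq F$, the group $\chi^{-1}(K)$ has non-uniform exponential growth if $K\in\mathcal F$, and contains free subgroups uniformly if $K\notin\mathcal F$.
\end{introtheorem}

The group $G$ in Theorem~\ref{thm:A} acts acylindrically on a hyperbolic space, and every element outside $H$ is loxodromic.
Every generating set of $G$ contains such an element, and this forces uniform growth.
For this approach to work, $H$ has to be acylindrically hyperbolic.
Sauer and Schesler~\cite{SS26} constructed an acylindrically hyperbolic Kazhdan group of non-uniform exponential growth.
It is a common quotient of infinitely many groups, provided by a theorem of Minasyan and Osin~\cite{MO19}, and that construction does not yield a finite presentation.
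We obtain the following strengthening.

\begin{introtheorem}\label{thm:C}
There is a finitely presented acylindrically hyperbolic Kazhdan group of non-uniform exponential growth.
\end{introtheorem}

Without property~(T), the example is explicit.
It is a semidirect product of $V$ with a right-angled Coxeter group whose generators are indexed by embeddings of the Cantor set into itself.
Generators with small disjoint images commute.
This allows us to adapt the generating sets of~\cite{SS26}, in which elements placed at opposite ends of a Schreier graph of Grigorchuk's group cannot interact in short words.
On the other hand, two generators whose images partition the Cantor set have a loxodromic product.

Finite presentability has a consequence for the space $\mathscr S_d$ of marked groups on $d$ generators.
Let $\mathscr N_d\subseteq\mathscr S_d$ be the set of groups of non-uniform exponential growth.
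Bartholdi~\cite[Open problem~7]{Bar17} asked whether $\mathscr N_d$ is dense in some uncountable open subset of $\mathscr S_d$.
The group $V$ does not settle this, since it is an isolated point.

\begin{introtheorem}\label{thm:D}
For every $d\geq2$, the interior of $\mathscr N_d$ is uncountable.
Its closure contains every finitely presented acylindrically hyperbolic group in $\mathscr S_d$ that has no non-trivial finite normal subgroup.
\end{introtheorem}

Bartholdi asked the same question for groups of intermediate growth, and we do not answer that version.

The generating sets and the counting argument in Sections~\ref{sec:generators} and~\ref{sec:growth} are adapted from~\cite{SS26}.
In Section~\ref{sec:quotient} we use small cancellation to make a subgroup surject onto a prescribed part of a quotient.
This technique goes back to Olshanskii~\cite{Ols93} and was developed in~\cite{BO08,Hul16,MO19}.
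Our control of elliptic elements follows the lifting arguments of Delzant--Gromov~\cite{DG08} and Coulon~\cite{Cou14,Cou16}.
Legaspi and Steenbock~\cite{LS26} used the same theory to preserve uniform growth in quotients.
Here it preserves uniform growth in a group while destroying it in a subgroup of index two.
These quotients give no information on residual finiteness, which leaves the following problem open.

\begin{question}
Does uniform exponential growth pass to subgroups of finite index in residually finite groups?
\end{question}

\section{Background on Thompson's group $V$}\label{sec:V}

All groups act from the left.
Let $\CC=\{0,1\}^{\mathbb N}$.
A \emph{cylinder} is a set $w\CC$, where $w$ is a finite binary word.
A map from a clopen subset of $\CC$ to $\CC$ is a \emph{prefix map} if its domain splits into finitely many cylinders, on each of which it has the form $w\xi\mapsto w'\xi$.
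Thompson's group $V$ consists of the bijective prefix maps $\CC\to\CC$.
It is infinite, simple and finitely presented, and it has exponential growth~\cite{CFP96,Hig74}.

\begin{notation}\label{not:partition}
Let $\CC=\bigsqcup_{y\in Y}w_y\CC$ be a partition into at least two cylinders.
We embed $\Sym(Y)$ into $V$ by letting $\sigma$ act as $w_y\xi\mapsto w_{\sigma y}\xi$.
For distinct $y,z\in Y$, identify $\CC$ with $w_y\CC\cup w_z\CC$ via $0\xi\mapsto w_y\xi$ and $1\xi\mapsto w_z\xi$.
For $v\in V$, let $v_{y,z}\in V$ act as $v$ on this union and trivially elsewhere.
Then $\sigma v_{y,z}\sigma^{-1}=v_{\sigma y,\sigma z}$.
\end{notation}

\begin{lemma}\label{lem:V-generation}
The group $V$ is generated by finitely many involutions.
For every partition as above, it is also generated by the elements $v_{y,z}$.
\end{lemma}
\begin{proof}
Call an element a \emph{swap} if it exchanges two disjoint cylinders via $w\xi\leftrightarrow w'\xi$ and fixes all other points.
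Subdividing the cylinders writes a swap as a product of swaps of arbitrarily small cylinders.
Hence every conjugate of a swap is a product of swaps.
As $V$ is simple and finitely generated, finitely many swaps generate it.
A swap of sufficiently small cylinders has the form $v_{y,z}$.
\end{proof}

\begin{definition}\label{def:chart}
A \emph{chart} is an injective prefix map $\CC\to\CC$ that is not surjective.
The group $V$ acts on the set $\mathcal X$ of charts by composition.
We write $x\perp x'$ if the images of $x$ and $x'$ are disjoint and do not cover $\CC$.
\end{definition}

\begin{lemma}\label{lem:charts}
The group $V$ acts transitively on $\mathcal X$ and on the ordered pairs $(x,x')$ with $x\perp x'$.
The stabilizer of a chart is isomorphic to $V$.
\end{lemma}
\begin{proof}
Any two non-empty clopen sets can be split into the same number of cylinders, so there is a bijective prefix map between them.
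Thus every bijective prefix map between proper clopen sets extends to an element of $V$.
This gives both transitivity statements.
The stabilizer of $x$ consists of the elements supported on the complement of $x(\CC)$, and a bijective prefix map from this complement to $\CC$ identifies it with $V$.
\end{proof}

\section{Background on Grigorchuk's group $\GG$}\label{sec:G}

The first Grigorchuk group $\GG$ is the group of automorphisms of the binary rooted tree generated by the set of involutions $S=\{a,b,c,d\}$.
Here $a$ changes the first letter of a word, while $b=(a,c)$, $c=(a,d)$ and $d=(1,b)$.
The action on each level $L_n=\{0,1\}^n$ is transitive.
We use the vertices
\[
\rho_n=1^n,\qquad \theta_n=a\rho_n,\qquad \eta_n=1^{n-1}0.
\]
Note that $b$, $c$ and $d$ fix $\rho_n$.
The next lemma follows from the description of the Schreier graphs in~\cite{BG00}; see~\cite[Section~3]{SS26}.

\begin{lemma}\label{lem:distance}
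In the Schreier graph of $L_n$ with respect to $S$, the vertices $\rho_n$ and $\eta_n$ are at distance $2^n-1$.
\end{lemma}

The \emph{inverted orbit} of a word $u=s_1\cdots s_q$ over $S$ at a point $p$ is
\[
\OO_p(u)=\{s_1\cdots s_i\,p\mid 0\leq i\leq q\}.
\]
Up to reversing the word, this agrees with the definition for right actions in~\cite{BE12}.
We need the following estimates from~\cite{Bar98} and~\cite[Proposition~4.4 and Lemma~4.9]{BE12}.

\begin{theorem}[Bartholdi, Bartholdi--Erschler]\label{thm:BE}
There are $\alpha<1$ and $C>0$ such that the following hold for $p=1^\infty$ and all $\ell\geq1$.
\begin{enumerate}
\item We have $\gamma_\GG^S(\ell)\leq\exp(C\ell^\alpha)$.
\item We have $|\OO_p(u)|\leq C\ell^\alpha$ for every word $u$ of length at most $\ell$.
\item These words give rise to at most $\exp(C\ell^\alpha)$ different sets $\OO_p(u)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:BE}
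The same estimates hold for $p=\rho_n$ and $p=\eta_n$, for every $n$.
\end{corollary}
\begin{proof}
Truncation to the first $n$ letters is $\GG$-equivariant and sends $1^\infty$ to $\rho_n$.
Changing the last letter is a $\GG$-equivariant map $L_n\to L_n$ that sends $\rho_n$ to $\eta_n$.
\end{proof}

\section{Background on acylindrical actions and small cancellation}\label{sec:SC}

An isometric action of $G$ on $X$ is \emph{acylindrical} if for every $\varepsilon$ there are $D$ and $M$ such that any two points at distance at least $D$ are both moved by at most $\varepsilon$ by no more than $M$ elements.
Suppose that $X$ is a hyperbolic length space and that the action is acylindrical.
Then every element is either \emph{elliptic}, meaning that it has bounded orbits, or \emph{loxodromic}, meaning that its stable translation length $\|g\|$ is positive.
A loxodromic element $g$ lies in a unique maximal virtually cyclic subgroup $E(g)$, which contains every element that conjugates a non-trivial power of $g$ into $\langle g\rangle$.
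A group is \emph{acylindrically hyperbolic} if it is not virtually cyclic and admits such an action with a loxodromic element.
We refer to~\cite{DGO17,Osi16} for these notions.
Results stated in the literature for graphs also apply to length spaces, since one may join any two points at distance at most one by an edge.

\begin{theorem}\label{thm:acyl}
The following statements hold.
\begin{enumerate}
\item \textup{\cite[Theorem~1.2]{Osi16}} Suppose that $G$ is not virtually cyclic and acts on a hyperbolic graph with a vertex $o$ and a loxodromic element $g$.
Suppose that for every $\varepsilon$ there is an $n$ such that only finitely many elements move both $o$ and $g^no$ by at most $\varepsilon$.
Then $G$ is acylindrically hyperbolic.
\item \textup{\cite[Theorem~1.2]{Osi16}, \cite[Lemma~5.6]{Hul16}} An acylindrically hyperbolic group without non-trivial finite normal subgroups acts acylindrically on a hyperbolic Cayley graph, possibly of infinite degree, with a loxodromic element $z$ such that $E(z)=\langle z\rangle$.
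\item \textup{\cite{Fuj15}} For every acylindrical action on a hyperbolic space there is an $M$ such that $g^M$ and $sg^Ms^{-1}$ freely generate a free group whenever $g$ is loxodromic and $s\notin E(g)$.
\end{enumerate}
\end{theorem}

We also use three standard facts about isometries.
For the first see~\cite[Proposition~3.2]{Kou98} or~\cite[Theorem~1.4]{BF21}.
The other two express the existence of quasi-centres and the quasi-convexity of displacement functions; see~\cite[Section~2]{Cou14}.

\begin{lemma}\label{lem:isometries}
For every $\delta$ there is a $D\geq1$ such that the following hold in every $\delta$-hyperbolic length space.
\begin{enumerate}
\item If $U$ is a finite set of isometries and all elements of $U\cup U^2$ are elliptic, then some point is moved by less than $D/2$ by every element of $U$.
\item Every elliptic isometry has an orbit of diameter less than $D$.
\item If an isometry moves $x$ and $y$ by less than $D$, then there are points $x=x_0,\dots,x_q=y$ with $d(x_i,x_{i+1})<1$, each of which it moves by less than $2D$.
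\end{enumerate}
\end{lemma}

It is convenient to state the small cancellation theorem for sequences of relators.
We write $A^{+D}$ for the $D$-neighbourhood of a set $A$.

\begin{definition}\label{def:sc}
Let $G$ act acylindrically on a hyperbolic graph $X$.
A sequence $(\RR_k)$ of finite subsets of $G$ is a \emph{small cancellation sequence} if the following hold.
\begin{enumerate}
\item For large $k$, every $r\in\RR_k$ is loxodromic and preserves a bi-infinite quasi-geodesic $\lambda_r$, with constants independent of $k$.
\item The numbers $\tau_k=\min_{r\in\RR_k}\|r\|$ tend to infinity.
\item For every fixed $D$ we have $\diam(\lambda_r^{+D}\cap g\lambda_{r'}^{+D})=o(\tau_k)$, uniformly over $r,r'\in\RR_k$ and $g\in G$, except when $r=r'$ and $g\in\langle r\rangle$.
\end{enumerate}
\end{definition}

In particular, $E(r)=\langle r\rangle$ for $r\in\RR_k$ and large $k$.
Let $N_k$ be the normal closure of $\RR_k$.
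Given $R>0$, rescale $X$ by the factor $100\pi\sinh(R)/\tau_k$.
The relators then have translation length at least $100\pi\sinh R$, while the hyperbolicity constant and the overlaps tend to zero.
The \emph{cone-off} $\dot X_k$ is obtained from this rescaled space by attaching a hyperbolic cone of radius $R$ along the quasi-axis of each conjugate of a subgroup $\langle r\rangle$ with $r\in\RR_k$.

The next theorem is due to Delzant--Gromov~\cite{DG08}, Coulon~\cite{Cou14,Cou16} and Dahmani--Guirardel--Osin~\cite[Section~5]{DGO17}.
For the acylindricity statement see~\cite[Propositions~5.33 and~5.40]{DGO17}.

\begin{theorem}[Small cancellation]\label{thm:sc}
There is a universal constant $\delta_1$ such that the following hold for every sufficiently large $R$, once $k$ is large enough.
\begin{enumerate}
\item The complement $\dot X_k\setminus X$ is a disjoint union of open cones, whose stabilizers are the conjugates of the subgroups $\langle r\rangle$.
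The inclusion of the rescaled space $X$ into $\dot X_k$ does not increase distances.
A subset of $X$ of diameter less than $R$ in $\dot X_k$ is bounded in $X$.
\item Every non-trivial element of $N_k$ moves every point of $X$ by at least $R/100$ in $\dot X_k$.
\item The quotient $\bar X_k=\dot X_k/N_k$ is a $\delta_1$-hyperbolic length space, on which $G/N_k$ acts acylindrically.
\end{enumerate}
\end{theorem}

Since the scaling factors tend to zero, (1) and (2) imply that a fixed non-trivial element of $G$ lies in $N_k$ for only finitely many $k$.

\section{Acylindrically hyperbolic extensions of Thompson's group $V$}\label{sec:P}

In this section and the next two, $K$ is a fixed finite group.
For Theorems~\ref{thm:A}, \ref{thm:C} and~\ref{thm:D}, only the trivial group is needed.

\begin{definition}\label{def:P}
Let $W_K$ be the right-angled Coxeter group with generators $t_{x,\kappa}$, for $x\in\mathcal X$ and $\kappa\in K$, in which $t_{x,\kappa}$ and $t_{x',\kappa'}$ commute precisely when $x=x'$ or $x\perp x'$.
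Let $(v,\mu)\in V\times K$ act by $t_{x,\kappa}\mapsto t_{vx,\mu\kappa}$, and set
\[
P_K=W_K\rtimes(V\times K).
\]
\end{definition}

This is a graph-wreath product in the sense of Kropholler and Martino~\cite{KM16}.
Its finite presentability follows from Cornulier's argument for wreath products~\cite{Cor06}, which we recall.

\begin{lemma}\label{lem:fp}
The group $P_K$ is finitely presented and has no non-trivial finite normal subgroup.
\end{lemma}
\begin{proof}
Fix $x_0\in\mathcal X$ and $v_0\in V$ with $x_0\perp v_0x_0$.
To a finite presentation of $V\times K$ add an involution $t$.
Require that $t$ commutes with a finite generating set of the stabilizer of $x_0$ in $V$, and with its own conjugates by $(1,\kappa)$ and $(v_0,\kappa)$ for all $\kappa\in K$.
By the first set of relations, the element $(v,\kappa)t(v,\kappa)^{-1}$ depends only on $vx_0$ and $\kappa$.
By the second set and Lemma~\ref{lem:charts}, these elements satisfy the defining relations of $W_K$.
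So the presented group is isomorphic to $P_K$ via $t\mapsto t_{x_0,1}$.

Suppose that $h=w(v,\kappa)$, with $w\in W_K$, has a finite conjugacy class.
As $V$ has no proper subgroup of finite index, it centralizes $h$.
Hence $v=1$, and the finite set of generators occurring in a reduced word for $w$ is $V$-invariant.
This set must be empty, so $h=\kappa$.
The conjugates $t_{x,1}\kappa t_{x,1}=t_{x,1}t_{x,\kappa}\kappa$, for $x\in\mathcal X$, are pairwise distinct unless $\kappa=1$.
\end{proof}

The next proof uses a variant of Hagen's contact graph~\cite{Hag14} together with strongly separated hyperplanes, as in~\cite{BC12,Gen19}.

\begin{proposition}\label{prop:AH}
The group $P_K$ is acylindrically hyperbolic.
\end{proposition}
\begin{proof}
The Cayley graph of $W_K$ is the $1$-skeleton of a CAT(0) cube complex, the Davis complex.
An element $wq\in P_K$, with $w\in W_K$ and $q\in V\times K$, acts on it by $u\mapsto w\,quq^{-1}$.
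Each hyperplane is labelled by a generator, and its carrier is convex.
If a hyperplane crosses the carrier of another, then their labels commute.

Let $\mathcal C$ be the graph on $W_K$ in which two vertices are adjacent if they lie in a common carrier.
We first check that $\mathcal C$ is hyperbolic.
For $u,u'\in W_K$, choose a geodesic $\gamma(u,u')$ in the Cayley graph.
Let $J$ be a hyperplane crossing it.
Any path from $u$ to $u'$ in $\mathcal C$ has an edge whose endpoints are separated by $J$, and a carrier containing these endpoints meets the carrier of $J$.
So $\gamma(u,u')$ lies in the $2$-neighbourhood of every such path.
In particular, triangles formed by the chosen paths are $2$-slim in $\mathcal C$.
Moreover, $\gamma(u,u')$ lies in a single carrier when $u$ and $u'$ are adjacent in $\mathcal C$.
These two properties imply hyperbolicity by~\cite[Proposition~3.1]{Bow14}.

Consider the charts $x(\xi)=0\xi$ and $y(\xi)=1\xi$, and put $s=t_{x,1}$ and $s'=t_{y,1}$.
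Since the images of $x$ and $y$ cover $\CC$, the generators $s$ and $s'$ do not commute, and no generator commutes with both.
For the same reason, only the identity of $V\times K$ fixes both of them.
The subgroup $\Lambda=\langle s,s'\rangle$ spans a convex line.
The hyperplanes $J_i$, $i\in\Z$, that cross this line are nested and are labelled alternately by $s$ and $s'$.
Thus no carrier is crossed by both $J_i$ and $J_{i+1}$.

Put $f(u)=i$ if $u$ lies between $J_i$ and $J_{i+1}$.
By the last observation, $f$ is $1$-Lipschitz on $\mathcal C$.
For $g=ss'$ we may choose the indices so that $f(g^n)=2n$.
Hence $g$ is loxodromic on $\mathcal C$.

Let $n\geq\varepsilon+1$, and suppose that $h=wq$ moves the vertices $1$ and $g^n$ by at most $\varepsilon$ in $\mathcal C$.
Then $f(h\cdot g^n)-f(h\cdot1)\geq2$, so the line $h\Lambda$ crosses two consecutive hyperplanes $J_i$ and $J_{i+1}$.
Comparing labels shows that $q$ preserves $\{s,s'\}$.
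This leaves at most two possibilities for $q$, and it gives $h\Lambda=w\Lambda$.
If $w\notin\Lambda$, the convex lines $\Lambda$ and $w\Lambda$ are disjoint and hence separated by a hyperplane.
That hyperplane crosses both $J_i$ and $J_{i+1}$, which is impossible.
So $w\in\Lambda$ and $|f(w)|\leq\varepsilon$, which leaves finitely many possibilities for $w$.
Now apply Theorem~\ref{thm:acyl}(1).
\end{proof}

\section{Generating sets for the groups $P_K$}\label{sec:generators}

Fix involutions $v^1,\dots,v^m$ that generate $V$.
Let $I=\{0,1,\dots,2m+1\}$ and $Y_n=L_n\times I$.
Choose a partition of $\CC$ into cylinders $w_y\CC$ indexed by $y\in Y_n$, and use Notation~\ref{not:partition}.
We write $t_{y,\kappa}$ for the generator of $W_K$ given by the chart $\xi\mapsto w_y\xi$ and by $\kappa\in K$.

These generators commute with each other because $|Y_n|\geq3$.
Moreover, $t_{y,\kappa}$ commutes with every element of $V$ that fixes $w_y\CC$ pointwise.
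It follows that the groups
\[
A_p=\bigl\langle\, v^j_{(p,2j-1),(p,2j)},\ t_{(p,2m+1),\kappa}\ \bigm|\ 1\leq j\leq m,\ \kappa\in K\,\bigr\rangle
\qquad(p\in L_n)
\]
are abelian of order at most $2^{m+|K|}$ and commute with each other.
They also commute with $\Sym(L_n\times\{0\})$.
We further put $B_p=\Sym(\{p\}\times I)$.

As in~\cite{SS26}, we use generators of four types.
\begin{itemize}
\item \textbf{Type 1: The Grigorchuk generators and $K$.}
These are the permutations $(p,i)\mapsto(sp,i)$ of $Y_n$ for $s\in S$, together with the elements of $K$.
\item \textbf{Type 2: The permutations over $\eta_n$.}
These are the elements of $B_{\eta_n}$.
\item \textbf{Type 3: The linking transposition.}
This is the transposition of $(\rho_n,0)$ and $(\theta_n,0)$.
\item \textbf{Type 4: The commuting involutions over $\rho_n$.}
These are the elements of $A_{\rho_n}$.
\end{itemize}
Let $T_n\subseteq P_K$ be the resulting finite symmetric set.

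\begin{proposition}\label{prop:generation}
The set $T_n$ generates $P_K$.
\end{proposition}
\begin{proof}
Consider the $\GG$-invariant graph on $L_n$ with edges $\{g\rho_n,g\theta_n\}$ for $g\in\GG$.
The component of $\rho_n$ is preserved by $b$, $c$ and $d$, which fix $\rho_n$, and by $a$, which sends $\rho_n$ to a neighbour.
Since $\GG$ is transitive on $L_n$, the graph is connected.

Conjugating the generators of types~2 and~3 by words in those of type~1, we therefore obtain the transpositions along the edges of a connected graph on $Y_n$.
Hence $\langle T_n\rangle$ contains $\Sym(Y_n)$.
Conjugating the generators of type~4 now gives all elements $v^j_{y,z}$, and these generate $V$ by Lemma~\ref{lem:V-generation}.
Finally, $\langle T_n\rangle$ contains $K$ and one generator of $W_K$, and $V\times K$ permutes the generators of $W_K$ transitively.
\end{proof}

\section{Growth estimates for the groups $P_K$}\label{sec:growth}

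\begin{lemma}\label{lem:normal-form}
Let $2\leq\ell\leq2^{n-3}$.
Every element of length at most $\ell$ over $T_n$ is a product $p_2p_3p_4p_1$, where $p_1$ is a product of at most $\ell$ generators of type~1 and
\[
p_2\in\prod_{p\in O}B_p,\qquad
p_3\in\Sym(O'\times\{0\}),\qquad
p_4\in\prod_{p\in O'}A_p.
\]
Here $O$ and $O'$ are inverted orbits at $\eta_n$ and $\rho_n$, respectively, of words of length at most $4\ell$.
\end{lemma}
\begin{proof}
Take a word of length at most $\ell$ over $T_n$.
Let $u=s_1\cdots s_q$ be the word formed by the Grigorchuk generators occurring in it, and put
\[
O=\OO_{\eta_n}(u),\qquad O'=\OO_{\rho_n}(aa\,s_1\,aa\,s_2\cdots aa\,s_q\,aa).
\]
The second word has length $3q+2\leq4\ell$.
The set $O'$ contains $s_1\cdots s_i\rho_n$ and $s_1\cdots s_i\theta_n$ for all $0\leq i\leq q$.

Move all letters of type~1 to the right, where they form $p_1$.
This replaces each remaining letter by its conjugate under an element $s_1\cdots s_i\kappa$ with $\kappa\in K$.
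Note that $K$ centralizes $V$ and normalizes each $A_p$.
So the conjugated letters of types~2, 3 and~4 lie in the three displayed groups, respectively.

The set $O$ lies within distance $\ell$ of $\eta_n$, and $O'$ lies within distance $4\ell$ of $\rho_n$.
As $5\ell<2^n-1$, they are disjoint by Lemma~\ref{lem:distance}.
Hence the first of the three groups commutes with the other two.
We have already seen that those two commute with each other.
We can therefore sort the conjugated letters by type.
\end{proof}

\begin{theorem}\label{thm:P}
There is a constant $C_K$ such that
\[
\gamma_{P_K}^{T_n}(\ell)\leq\exp(C_K\ell^\alpha\log\ell)
\qquad\text{for all $n$ and all }2\leq\ell\leq2^{n-3}.
\]
In particular, $\omega(P_K)=1$.
Every quotient of $P_K$ in which $V$ has non-trivial image has non-uniform exponential growth.
\end{theorem}
\begin{proof}
Put $M=\lceil C(4\ell)^\alpha\rceil$.
By Theorem~\ref{thm:BE} and Corollary~\ref{cor:BE}, there are at most $|K|e^M$ choices for $p_1$ and at most $e^{2M}$ choices for the pair $(O,O')$ in Lemma~\ref{lem:normal-form}.
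Both sets have at most $M$ elements.
Thus
\[
\gamma_{P_K}^{T_n}(\ell)\leq|K|\,e^{3M}\cdot(|I|!)^M\cdot M!\cdot2^{(m+|K|)M},
\]
which gives the estimate.
Taking $\ell=2^{n-3}$ and using Proposition~\ref{prop:generation}, we get
\[
\omega(P_K)\leq\exp(C_K\ell^{\alpha-1}\log\ell)\longrightarrow1
\qquad(n\to\infty).
\]
Every quotient $Q$ of $P_K$ therefore satisfies $\omega(Q)=1$.
If the image of $V$ in $Q$ is non-trivial, then $V$ embeds into $Q$, so $Q$ has exponential growth.
\end{proof}

\section{Quotients with controlled elliptic elements}\label{sec:quotient}

We now construct the quotients used in the main theorems.
The two ingredients are a supply of relators and a way to lift elliptic elements.

\subsection*{The relators}

\begin{lemma}\label{lem:relators}
Let $G$ act acylindrically on a hyperbolic graph $X$, and let $e\geq1$ be an integer.
For $1\leq j\leq q$, let $z_j$ be a loxodromic element with $E(z_j)=\langle z_j\rangle$, and let $f_j,g_j\in G\setminus\langle z_j\rangle$.
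Assume that any two of the $z_j$ are equal or have no conjugate non-trivial powers.
Put
\[
r_j=g_j\,z_j^{n(j,1)}\,f_j\,z_j^{n(j,2)}\cdots f_j\,z_j^{n(j,k)},
\qquad n(j,i)=ek(jk+i).
\]
Then the sets $\RR_k=\{r_1,\dots,r_q\}$ form a small cancellation sequence.
\end{lemma}
\begin{proof}
In this proof, all constants are independent of $k$.
The exponents $n(j,i)$ have order of magnitude $k^2$, and any two of them differ by at least $k$.

Fix a vertex $o$.
Each coset $h\langle z_j\rangle$ determines a quasi-geodesic $h\langle z_j\rangle o$, which we call its \emph{line}.
We use a standard consequence of acylindricity; see~\cite[Proposition~6]{BF02} and~\cite[Section~6.1]{DGO17}.
If two lines stay $D$-close for sufficiently long in terms of $D$, then the stabilizers of their cosets intersect non-trivially.
By our assumptions on the $z_j$, this happens only if the cosets are equal.

The periodic word $\cdots r_jr_j\cdots$ traces an $r_j$-invariant path $\lambda_{r_j}$.
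It consists of \emph{blocks}, given by the powers of $z_j$, and of \emph{junctions} of bounded length, given by $f_j$ and $g_j$.
Each block runs along a line.
Consecutive blocks belong to distinct cosets because $f_j,g_j\notin\langle z_j\rangle$.
So the Gromov products of consecutive blocks at their junction are bounded, while the lengths of the blocks tend to infinity.
By the local-to-global principle, $\lambda_{r_j}$ is a quasi-geodesic with uniform constants for large $k$.
In particular, $\|r_j\|$ has order of magnitude $k^3$.

Fix $D$, and suppose that $\diam(\lambda_r^{+D}\cap g\lambda_{r'}^{+D})>Mk^2$ for a large constant $M$.
It remains to show that $r=r'$ and $g\in\langle r\rangle$ when $k$ is large.
The two paths have subpaths at bounded Hausdorff distance, each containing at least ten blocks.

Away from the ends of these subpaths, every junction of one lies within bounded distance of a junction of the other.
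Otherwise a single line would stay close for a long time to both lines adjacent to that junction, and the two cosets would coincide.
So several consecutive blocks of $\lambda_r$ are matched with consecutive blocks of $g\lambda_{r'}$, with endpoints at bounded distance.
Matched blocks belong to the same coset, and their exponents differ by a bounded amount.
For large $k$ the exponents are therefore equal.

This gives $r=r'$.
After multiplying $g$ on the right by a power of $r$, some block $\beta$ of $\lambda_r$ is matched with $g\beta$, and the next block $\beta'$ is matched with the $g$-translate of a neighbour of $\beta$.
The two neighbours of $\beta$ have different exponents, so $\beta'$ is matched with $g\beta'$.
Thus $g$ stabilizes two distinct cosets, and hence $g=1$.
\end{proof}

\subsection*{Lifting elliptic elements}

Let $D$ be the constant of Lemma~\ref{lem:isometries} for $\delta=\delta_1$.
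From now on we apply Theorem~\ref{thm:sc} with a fixed radius $R\geq10^4D$ and a large $k$, which we drop from the notation.

\begin{lemma}\label{lem:lifting}
Let $\bar U\subseteq G/N$ be a finite set such that all elements of $\bar U\cup\bar U^2$ are elliptic on $\bar X$.
Then $\bar U$ is the image of a finite set $U\subseteq G$ such that all elements of $U\cup U^2$ are elliptic on $X$.
\end{lemma}
\begin{proof}
We may assume that $\bar U$ contains a non-trivial element.
Call a point $x\in\dot X$ \emph{good} if some $h\in G\setminus N$ moves it by less than $2D$.
Such an $h$ preserves no cone, so every path from $x$ to $hx$ meets $X$.
Hence a good point lies within $2D$ of $X$.
By Theorem~\ref{thm:sc}(2), non-trivial elements of $N$ move it by at least $R/100-4D>20D$.
This yields the following uniqueness property.
\begin{equation}\label{eq:unique}
\parbox{0.8\textwidth}{Two elements of $G$ that have the same image in $G/N$ and move a common good point by less than $10D$ are equal.}
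\end{equation}

By Lemma~\ref{lem:isometries}(1), there are a point $x\in\dot X$ and a set $U$ of lifts of the elements of $\bar U$ that move $x$ by less than $D/2$.
The point $x$ is good.
Let $g\in U\cup U^2$, so that $d(x,gx)<D$.
If its image $\bar g$ is trivial, then $g=1$ by~\eqref{eq:unique}.

Suppose that $\bar g\neq1$.
By parts (2) and (3) of Lemma~\ref{lem:isometries}, there is a chain $\bar x=\bar x_0,\dots,\bar x_q$ in $\bar X$, with steps of length less than $1$, such that $\bar g$ moves each $\bar x_i$ by less than $2D$ and $\diam(\langle\bar g\rangle\bar x_q)<D$.
Lift it to a chain $x=x_0,\dots,x_q$ in $\dot X$ with steps of length less than $1$.
Each $x_i$ is moved by less than $2D$ by some lift of $\bar g$, and so is good.
If $g$ moves $x_i$ by less than $2D$, then it moves $x_{i+1}$ by less than $2D+2$.
By~\eqref{eq:unique}, it is then the lift that moves $x_{i+1}$ by less than $2D$.
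By induction, $d(x_q,gx_q)<2D$.

For $j\in\Z$, let $g_j$ be the lift of $\bar g^j$ that moves $x_q$ by less than $D$.
By~\eqref{eq:unique} we have $g_0=1$ and $gg_j=g_{j+1}$, so $g_j=g^j$.
Hence a point of $X$ within $2D$ of $x_q$ has a $\langle g\rangle$-orbit of diameter at most $5D<R$ in $\dot X$.
This orbit is bounded in $X$ by Theorem~\ref{thm:sc}(1).
\end{proof}

\subsection*{The quotient}

\begin{proposition}\label{prop:quotient}
Let $Q_1,\dots,Q_p$ be finitely presented acylindrically hyperbolic groups without non-trivial finite normal subgroups, and let $Q_0$ be a non-trivial free group of finite rank.
Let $\chi$ be an epimorphism from $G_0=Q_0*Q_1*\dots*Q_p$ to a finite group $F$.
There is a finitely presented quotient $G=G_0/N$ with $N\leq\ker\chi$ such that the following hold for the induced map $\chi\colon G\to F$.
\begin{enumerate}
\item The quotient map is injective on a prescribed finite subset of $G_0$.
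\item For $i\geq1$, the image of $Q_i$ in $G$ is $\chi^{-1}(\chi(Q_i))$.
\item The group $G$ acts acylindrically on a hyperbolic space in such a way that, if $\bar U\subseteq G$ is finite and $\bar U\cup\bar U^2$ contains no loxodromic element, then $\chi(\bar U)$ lies in a conjugate of $\chi(Q_i)$ for some $i\geq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $i\geq1$, choose a generating set of $Q_i$ and an element $z_i\in Q_i$ as in Theorem~\ref{thm:acyl}(2).
Choose a basis of $Q_0$.
Let $X$ be the Cayley graph of $G_0$ with respect to the union of these generating sets.
It consists of isometric copies of the Cayley graphs of the factors, which we call \emph{pieces}, glued along vertices in a tree-like pattern.
So $X$ is hyperbolic.

We check that the action on $X$ is acylindrical.
Suppose that $g$ moves two vertices $x$ and $y$ by at most $\varepsilon$, where $d(x,y)>8\varepsilon$, and fix a geodesic $[x,y]$.
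Every path from $x$ to $y$ contains the vertices at which $[x,y]$ passes from one piece to the next.
Suppose first that one such vertex $o$ is farther than $\varepsilon$ from both $x$ and $y$.
Then $o\in g[x,y]$, so $g^{-1}o$ is a vertex of $[x,y]$ within $\varepsilon$ of $o$.
This leaves at most $2\varepsilon+1$ possibilities for $g$.
Otherwise there are vertices $x'$ and $y'$ of a single piece within $\varepsilon$ of $x$ and $y$, and $g$ moves them by at most $3\varepsilon$.
If $g$ did not preserve this piece, geodesics from $x'$ to $gx'$ and from $y'$ to $gy'$ would share a vertex, giving $d(x,y)\leq8\varepsilon$.
So $g$ preserves the piece, and acylindricity of the corresponding factor gives the required bound.

Free factors are malnormal, so $E(z_i)=\langle z_i\rangle$ also holds in $G_0$.
Different $z_i$ lie in different free factors and thus have no conjugate non-trivial powers.
Since $Q_i$ is not virtually cyclic, there is an element $f_i\in(Q_i\cap\ker\chi)\setminus\langle z_i\rangle$.
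Let $\Sigma$ be a finite generating set of $\ker\chi$.
Apply Lemma~\ref{lem:relators}, with $e=|F|$, to all triples $(z_i,f_i,g)$ with $i\geq1$ and $g\in\Sigma\setminus Q_i$.
Let $N$ be the normal closure of the resulting relators for a large $k$.

The relators lie in $\ker\chi$, and the group $G=G_0/N$ is finitely presented.
Assertion (1) follows from the remark after Theorem~\ref{thm:sc}.
The relators identify every element of $\Sigma\setminus Q_i$ with an element of $Q_i$.
So the image of $Q_i$ contains the kernel of $\chi\colon G\to F$, which proves (2).

For (3) we use the action on $\bar X$ from Theorem~\ref{thm:sc}.
Given $\bar U$, let $U\subseteq G_0$ be the lift provided by Lemma~\ref{lem:lifting}.
By the normal form for free products, every element that is elliptic on $X$ is conjugate into some $Q_i$ with $i\geq1$.
So every element of $U\cup U^2$ fixes a vertex of the Bass--Serre tree of $G_0$.
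By Serre's lemma~\cite[Section~I.6.5]{Ser80}, the elements of $U$ have a common fixed vertex.
Hence $U$ is conjugate into a free factor.
If this factor is $Q_0$, then $U\subseteq\{1\}$.
In all cases (3) follows.
\end{proof}

\section{Uniform exponential growth in subgroups of finite index}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $Q_1,\dots,Q_p$ consist of the groups $P_K$ for $K\in\mathcal F$, together with an infinite torsion-free hyperbolic Kazhdan group $\Delta$, such as a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$.
They satisfy the hypotheses of Proposition~\ref{prop:quotient} by Lemma~\ref{lem:fp} and Proposition~\ref{prop:AH}.
Let $\chi$ map a free group $Q_0$ onto $F$, map each $P_K$ onto $K$ by the natural projection, and map $\Delta$ trivially.
Note that $\mathcal F$ contains the trivial subgroup $1$.
Choose the quotient $G$ from Proposition~\ref{prop:quotient} so that some non-trivial element of $V\leq P_1$ survives.

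Then $V$ embeds into the kernel of $\chi\colon G\to F$.
So all the groups $\chi^{-1}(K)$ have exponential growth.
The kernel is a quotient of $\Delta$ and has finite index in $G$, so $G$ is a Kazhdan group.

If $K\in\mathcal F$, then $\chi^{-1}(K)$ is a quotient of $P_K$.
Hence $\omega(\chi^{-1}(K))=1$ by Theorem~\ref{thm:P}.

Now let $K\notin\mathcal F$, and let $\bar U$ be any finite generating set of $\chi^{-1}(K)$.
Then $\chi(\bar U)$ generates $K$, so it lies in no conjugate of a member of $\mathcal F$.
By Proposition~\ref{prop:quotient}(3), there is a loxodromic element $g\in\bar U\cup\bar U^2$.
Since $\chi^{-1}(K)$ is not virtually cyclic, some $s\in\bar U$ lies outside $E(g)$.
By Theorem~\ref{thm:acyl}(3), the elements $g^M$ and $sg^Ms^{-1}$ freely generate a free group, where $M$ depends only on the action.
Both have length at most $2M+2$ over $\bar U$.
So $\chi^{-1}(K)$ contains free subgroups uniformly.
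\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:C}]
Apply the preceding construction to $F=\Z/2\Z$ and $\mathcal F=\{1\}$, and let $H\leq G$ be the kernel of $\chi$.
This proves Theorem~\ref{thm:A}.
The group $H$ is finitely presented and has property~(T), since it has finite index in $G$.
It is not virtually cyclic, and it contains the square of a loxodromic element of $G$.
So it is acylindrically hyperbolic, which proves Theorem~\ref{thm:C}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $\Gamma\in\mathscr S_d$ be finitely presented and acylindrically hyperbolic, without non-trivial finite normal subgroups.
The free group of rank $d$ is an example.
Repeat the construction of $H$ with $\Gamma$ as an additional free factor on which $\chi$ is trivial.
By Proposition~\ref{prop:quotient}, the group $H$ is then a quotient of $\Gamma$, and the quotient map can be made injective on any given ball.
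With the induced marking, $H$ is therefore arbitrarily close to $\Gamma$.
It suffices to find an uncountable open neighbourhood of $H$ inside $\mathscr N_d$.

Recall that $H$ is a quotient of $P_1$ into which $V$ embeds.
Fix a non-trivial $v\in V$, and let $\mathscr U\subseteq\mathscr S_d$ be the set of marked quotients of $H$ in which $v$ survives.
This set contains $H$.
It is open because it is defined by finitely many relations and one inequation.
By Theorem~\ref{thm:P}, it is contained in $\mathscr N_d$.

As $H$ is acylindrically hyperbolic, every countable group embeds into a quotient of $H$~\cite[Section~8]{DGO17}.
There are uncountably many finitely generated groups up to isomorphism, and a countable group contains only countably many of them.
So $H$ has uncountably many normal subgroups.
At most two of them contain $v$, because the quotient of $P_1$ by the normal closure of $v$ has order two.
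Hence $\mathscr U$ is uncountable.
\end{proof}

\appendix
\section{Notation}

\begin{center}
\small
\begin{tabular}{@{}p{0.17\textwidth}p{0.56\textwidth}p{0.19\textwidth}@{}}
\textbf{Symbol}&\textbf{Meaning}&\textbf{Where}\\\hline
$v_{y,z}$&Copy of $v\in V$ on two cylinders&Notation~\ref{not:partition}\\
$\mathcal X$, $\perp$&Charts and their disjointness relation&Definition~\ref{def:chart}\\
$\rho_n,\theta_n,\eta_n$&Distinguished vertices of the level $L_n$&Section~\ref{sec:G}\\
$\OO_p(u)$&Inverted orbit of the word $u$ at $p$&Section~\ref{sec:G}\\
$E(g)$&Maximal virtually cyclic subgroup containing $g$&Section~\ref{sec:SC}\\
$\dot X$, $\bar X$&Cone-off and its quotient&Section~\ref{sec:SC}\\
$W_K$, $P_K$&Coxeter group and its semidirect product with $V\times K$&Definition~\ref{def:P}\\
$A_p$, $B_p$, $T_n$&Finite subgroups and generating set of $P_K$&Section~\ref{sec:generators}
\end{tabular}
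\end{center}

\end{document}
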